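\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\G}{\mathbf{G}}
\newcommand{\Levi}{\mathbf{L}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\opp}{\mathrm{opp}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
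\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Splendid equivalences and Jordan decomposition for arbitrary overgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bonnaf\'e--Rouquier bimodule extends to its full stabilizer in the automorphism group of a finite group of Lie type, for every type and every non-defining prime. The resulting Morita equivalences between overgroups come from splendid Rickard equivalences. The corresponding bimodules for local subgroups extend as well.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Jordan decomposition of blocks}

Let $\G$ be a connected reductive group over $\overline{\mathbb F}_p$ with a Steinberg endomorphism $F$ and dual $(\G^*,F^*)$. Let $(\cO,K,k)$ be a large enough $\ell$-modular system, where $\ell\neq p$. We consider a semisimple $\ell'$-element $s\in(\G^*)^{F^*}$ and an $F^*$-stable Levi subgroup $\Levi^*$ such that
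\begin{equation}\tag{$*$}\label{star}
\C^\circ_{\G^*}(s)\subseteq\Levi^*\quad\text{and}\quad \C_{\G^*}(s)^{F^*}\text{ normalizes }\Levi^*.
\end{equation}
This holds for every $F^*$-stable Levi subgroup containing $\C^\circ_{\G^*}(s)\C_{\G^*}(s)^{F^*}$. It also holds for the smallest Levi subgroup containing $\C^\circ_{\G^*}(s)$; we call this the \emph{minimal case}. Let $\Levi$ be dual to $\Levi^*$, let $\Levi\U$ be a parabolic subgroup with unipotent radical $\U$, and let $\Y_\U$ be its Deligne--Lusztig variety. With the Brou\'e--Michel idempotents we put
\[
e=e_s^{\Levi^F},\qquad M_\U=H_c^{\dim\Y_\U}(\Y_\U,\cO)e,\qquad N_0=\N_{\G^F}(\Levi,e).
\]

Bonnaf\'e--Rouquier \cite{BR} proved that $M_\U$ induces a Morita equivalence between $\cO\Levi^Fe$ and $\cO\G^Fe_s^{\G^F}$ when $\C_{\G^*}(s)\subseteq\Levi^*$. Bonnaf\'e--Dat--Rouquier \cite{BDR} showed that the isomorphism class of $M_\U$ does not depend on $\U$, and stated Morita and splendid Rickard equivalences with $\cO N_0e$ under \eqref{star}. Their proof that $M_\U$ extends to $N_0$ is incomplete. For simple $\G$, Ruhstorfer \cite{Ru1} obtained the extension when $N_0/\Levi^F$ is cyclic or $\ell\nmid q^2-1$, where $F$ defines an $\mathbb F_q$-structure.

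\subsection*{Overgroups and automorphisms}

Applications to local-global conjectures require such equivalences for groups containing $\G^F$ as a normal subgroup. The main theorem of \cite{Ru2} provides a Morita equivalence for $\tilde\G^F\langle F_0,\sigma\rangle$, where $\tilde \G$ is a regular embedding and $F_0,\sigma$ are suitable commuting automorphisms. It assumes that $N_0=\Levi^F$ and that the order of $\sigma$ is prime to $\ell$, and the reduction to $\langle F_0,\sigma\rangle$ excludes type $D_4$. A splendid version is left open in \cite[Remark 5.12]{Ru2}. We remove these restrictions and prove the splendid version.

If $\G^F$ is quasi-simple, its automorphisms lift to bijective morphisms of $\G$, uniquely up to powers of $F$. So they permute the $F$-stable subgroups of $\G$.

\begin{theo}[see Theorem \ref{simple}]\label{A}
Let $\G$ be simple and simply connected with $\G^F/\mathrm Z(\G^F)$ simple, and assume \eqref{star}. Let $E$ be any finite group with normal subgroup $\G^F$, put $N=\N_E(\Levi,e)$, and suppose that $E=\G^FN$. Put $\cD=(\G^F\times(\Levi^F)^{\opp})\Delta N$. There is a bounded complex $C$ of $\cO\cD$-modules, with a single non-zero cohomology module $M$, such that:
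\begin{enumerate}
\item[(a)] $M$ extends $M_\U$;
\item[(b)] $\Ind_\cD^{E\times N^{\opp}}M$ induces a Morita equivalence between $\cO Ne$ and $\cO Ee_s^{\G^F}$;
\item[(c)] $\Ind_\cD^{E\times N^{\opp}}C$ induces a splendid Rickard equivalence between these algebras.
\end{enumerate}
\end{theo}

In the minimal case the condition $E=\G^FN$ only says that $E$ fixes $e_s^{\G^F}$ (Lemma \ref{frattini}). The choice $E=\tilde\G^F\langle F_0,\sigma\rangle$ gives \cite[Theorem B]{Ru2} with no hypothesis on $\sigma$. We deduce Theorem \ref{A} from a result on all reductive groups.

\begin{theo}[see Theorem \ref{main}]\label{B}
The conclusions of Theorem \ref{A} hold for any connected reductive group $\G$, provided that $E$ acts through algebraic automorphisms of $\G$ commuting with $F$, as in Definition \ref{algext}.
\end{theo}

For $E=\G^F$ this establishes the Morita and splendid Rickard equivalences of \cite{BDR} for all $\G$ and all $\ell$. The complex $C$ cannot always be taken to be the cohomology complex of $\Y_\U$, see Example \ref{counter}.

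Several recent works are related. Eaton--Eisele--Kessar--Linckelmann--Schaeffer Fry \cite[Section 6]{EEKLS} extend the Morita equivalences to overgroups acting by diagonal and field automorphisms, and reductions for particular overgroups occur in \cite[Section 8]{Fan} and \cite{Hyp}. When $\ell$ is not a torsion prime for $\G^*$, Eteve \cite{Et} constructs an endoscopic equivalence that is compatible with automorphisms. Solleveld \cite{So} treats disconnected groups with coefficients of characteristic zero. These last two results also cover isolated elements $s$. For such elements $\Levi=\G$, and our theorems say nothing new.

\subsection*{Intertwining operators}

The isomorphisms $\Theta_{\V,\U}:M_\U\to M_\V$ of \cite{BDR} do not compose transitively. The key step is to compute the defect.

\begin{theo}[see Theorem \ref{law}]\label{Cthm}
Let $\Psi_{\V,\U}$ be $\Theta_{\V,\U}$ multiplied by an explicit power of $\sqrt p$. Then
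\[
\Psi_{\W,\V}\Psi_{\V,\U}=\epsilon(\U,\V,\W)\Psi_{\W,\U},
\]
where $\epsilon$ is an explicit sign that does not depend on $s$.
\end{theo}

We then show that $\epsilon$ defines the trivial class in group cohomology. For tori and coefficients in $\overline{\mathbb Q}_\ell$ this class was studied by Kaletha \cite{Ka}, who proved its vanishing in the situations needed for supercuspidal $L$-packets. For the splendid equivalence we show that, in the minimal case, a Sylow $\ell$-subgroup of $N$ normalizes a parabolic subgroup with Levi complement $\Levi$. We correct the cohomology complex of its variety by linear representations, induce it, and take a direct summand.

\subsection*{Local equivalences}

Since $\epsilon$ is independent of $s$, the same method applies to centralizers.

\begin{theo}[see Theorem \ref{local}]\label{D}
In the situation of Theorem \ref{A} or Theorem \ref{B}, let $Q$ be any $\ell$-subgroup of $\Levi^F$. Then $H_c^{\dim}(\Y^{\N_\G(Q)}_{\C_\U(Q)},\cO)\br_Q(e)$ extends to $(\N_{\G^F}(Q)\times\N_{\Levi^F}(Q)^{\opp})\Delta\N_N(Q)$.
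\end{theo}

\section{Representation theory}

This section contains a criterion for a resolution of a Morita bimodule to be a Rickard complex.

\subsection{Conventions}

The field $K$ is a finite extension of $\mathbb Q_\ell$ with ring of integers $\cO$ and residue field $k$. It contains a fixed $\sqrt p$ and enough roots of unity for the finite groups considered and for Lemma \ref{split}. We identify central idempotents over $k$ with their lifts to $\cO$. We write $\Delta H=\{(h,h^{-1})\mid h\in H\}$, and $\Br_R$ and $\br_R$ denote the Brauer functor and the Brauer morphism. For $H\le G$, a complex of $\cO G$-$\cO H$-bimodules is \emph{splendid} if its terms are relatively $\Delta H$-projective $\ell$-permutation modules. A complex is \emph{split} if it is homotopy equivalent to its cohomology.

\subsection{Endosplit complexes}

Following \cite[Section 7]{Ri2}, a bounded complex $C$ of $\ell$-permutation $\cO G$-modules is \emph{endosplit} if the complex of $\cO G$-modules $\End^\bullet_\cO(C)$ is split with cohomology in degree $0$. Then $H^*(C)$ lies in one degree. The property passes to restrictions, direct summands, duals and tensor products. We use two standard facts.

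\smallskip
(E1) \emph{$C$ is endosplit if and only if, for every $\ell$-subgroup $R$, the complex $\Br_R(C)$ has cohomology in at most one degree.}

Indeed, $\Br_R\End^\bullet_\cO(C)=\End^\bullet_k(\Br_RC)$. A bounded complex of $\ell$-permutation $kG$-modules is split if all its Brauer quotients have cohomology only in degree $0$ \cite[Lemma A.3]{BDR}. The same holds over $\cO$, since a complex of $\ell$-permutation modules without contractible summands has none after reduction.

\smallskip
(E2) \emph{Let $C$ be endosplit. For $H\le G$, the endomorphism ring of $C$ in the homotopy category of $\cO H$ is $\End_{\cO H}(H^*(C))$, compatibly with relative traces.}

Hence direct summands of $C$, up to homotopy, correspond to those of $H^*(C)$. By Higman's criterion, $C$ is relatively $H$-projective in the homotopy category if and only if $H^*(C)$ is relatively $H$-projective. If $R$ is a vertex of a summand of $H^*(C)$, then $\End_\cO(H^*(C))$ has non-zero Brauer quotient at $R$, so $\Br_R(C)$ is not acyclic.

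\smallskip
The next result is a variant of \cite[Section 7]{Ri2} and \cite[Section 9.11]{Li} that does not refer to source algebras.

\begin{proposition}\label{rickard}
Let $G,H$ be finite groups and let $b,c$ be central idempotents of $\cO G$ and $\cO H$. Let $C$ be a complex of $\cO Gb$-$\cO Hc$-bimodules that is endosplit for $G\times H^{\opp}$ and whose terms are projective on both sides. If $H^*(C)$ induces a Morita equivalence between $\cO Gb$ and $\cO Hc$, then $C$ induces a Rickard equivalence.
\end{proposition}

\begin{proof}
The complex $X=\End^\bullet_{\cO G}(C)$ has cohomology $\cO Hc$, in degree $0$. By symmetry it suffices to show that $X$ is split over $H\times H^{\opp}$. This can be tested on $\ell$-subgroups $R$ of $H\times H^{\opp}$, and we use induction on $|R|$.

Consider $W=\End^\bullet_\cO(C)$, where $G$ acts by conjugation and $H\times H^{\opp}$ acts through the two copies of $C$. It is endosplit for $G\times R$, and $X=W^G$. Its terms are projective over $\cO G$, so $\Br_{R'}(W)=0$ if $R'\cap G\neq1$. By (E2), $W$ is up to homotopy a summand of a sum of complexes $\Ind_{R'}^{G\times R}(W|_{R'})$ with $R'\cap G=1$. Taking $G$-fixed points shows that $X|_R$ is a summand of a sum of complexes $\Ind_{R'}^R(W|_{R'})$, where $R'$ is identified with its image in $R$.

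Let $X_1$ be an indecomposable summand of $X|_R$ in the homotopy category. If $X_1$ is projective relative to a proper subgroup of $R$, then it is split by induction. Otherwise it is a summand of some $W|_{R'}$ with $R'\cong R$, so it is endosplit. By (E2), $H^0(X_1)$ is then indecomposable with vertex $R$. It is a summand of the permutation module $\cO H$, so $R$ fixes an element of $H$. Thus $R$ is conjugate to a subgroup of $\Delta H$. But $X|_{\Delta H}$ is split, because $C$ is endosplit and hence $W$ is split over $G\times\Delta H$.
\end{proof}

\section{Deligne--Lusztig varieties and intertwining operators}

We recall the construction of the operators $\Theta_{\V,\U}$ and compute their composites.

\subsection{Generalized Deligne--Lusztig varieties}

Let $\Levi$ be an $F$-stable Levi subgroup of $\G$. Let $\cU$ be the set of unipotent radicals of parabolic subgroups with Levi complement $\Levi$. In this section $e$ may be any \emph{regular} idempotent, that is, any sum of idempotents $e_t^{\Levi^F}$ with $\C^\circ_{\G^*}(t)\subseteq\Levi^*$. By \cite[Theorem 11.7]{BR},
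\begin{equation}\label{vanish}
H^i_c(\Y_\U,\Lambda)e=0\qquad\text{for }i\ne\dim\Y_\U\text{ and }\Lambda\in\{\cO,k\}.
\end{equation}
In particular $M_\U$ is projective on both sides. We fix an isomorphism $\mathbb Z_\ell(1)\cong\mathbb Z_\ell$ and omit Tate twists.

For a sequence $\U_\bullet=(\U_1,\dots,\U_r)$ in $\cU$ put
\[
\Y(\U_\bullet)=\{(g_i\U_i)_{1\le i\le r}\mid g_i^{-1}g_{i+1}\in\U_i\U_{i+1}\text{ for }1\le i\le r\},
\]
where $\U_{r+1}=F\U_1$ and $g_{r+1}=F(g_1)$. Thus $\Y(\U)=\Y_\U$. For $2\le j\le r$ consider the closed subvariety on which $g_{j-1}^{-1}g_{j+1}\in\U_{j-1}\U_{j+1}$. Equivalently, the cosets in positions $j-1,j,j+1$ have a common representative. On this subvariety, forgetting the $j$th coordinate is a base change of
\[
\G/(\U_{j-1}\cap\U_j\cap\U_{j+1})\to\G/(\U_{j-1}\cap\U_{j+1}),
\]
whose fibres are affine spaces. Restriction followed by the trace of this fibration gives a map $\delta_j$ from $H_c^*(\Y(\U_\bullet))$ to the cohomology of the variety with $\U_j$ deleted. By \cite[Theorem 6.2]{BDR}, $\delta_j$ is an isomorphism on the $e$-parts. It preserves the middle degree, so it is an isomorphism between the $\cO$-free bimodules $M(\U_\bullet)=H_c^{\dim}(\Y(\U_\bullet),\cO)e$.

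We say that $\V$ lies \emph{between} $\U$ and $\W$ if $\U\cap\W\subseteq\V$. If $\U_j$ lies between its neighbours, the closed subvariety is everything and $\delta_j$ comes from an isomorphism of varieties.

The shift
\[
\Y(\U_1,\dots,\U_r)\to\Y(\U_2,\dots,\U_r,F\U_1),\qquad (g_i\U_i)\mapsto(g_{i+1}\U_{i+1}),
\]
is finite and bijective. Let $\Sigma$ be the inverse of the pull-back along it. Then $\Sigma^r=(F^*)^{-1}$, where $F^*$ now denotes pull-back along $F$. The operator of \cite{BDR} is
\[
\Theta_{\V,\U}=\delta_2\Sigma\delta_2^{-1}:\ M_\U\to M(\U,\V)\to M(\V,F\U)\to M_\V .
\]
We have $\Theta_{\U,\U}=1$.

Let $q(\U,\V)$ be the degree of $F$ on $\U/(\U\cap\V)$, and let $q(\U,\V,\W)$ be its degree on $(\U\cap\W)/(\U\cap\V\cap\W)$. Each is a product, over the relevant roots $\alpha$, of the degree of $F$ on the root subgroup. This degree is a power of $p$ and is the same for $\alpha$ and $-\alpha$. Counting roots gives
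\begin{equation}\label{qq}
q(\U,\V)\,q(\V,\W)=q(\U,\V,\W)^2\,q(\U,\W).
\end{equation}
The trace commutes with base change, and a finite map between fibres multiplies it by the degree. Hence
\begin{equation}\label{shift}
\Sigma\delta_j=\delta_{j-1}\Sigma\ \ (3\le j\le r),\qquad
\Sigma^{r-1}\delta_j=q(\U_{j-1},\U_j,\U_{j+1})\,\delta_j\Sigma^r\ \ (2\le j\le r).
\end{equation}

\begin{lemma}\label{trans}
Let $\Levi_0$ be an $F$-stable Levi subgroup of $\Levi$. Let $\U'_\bullet$ be a sequence of $r$ unipotent radicals of parabolic subgroups of $\Levi$ with Levi complement $\Levi_0$. The map $((g_i\U_i),(l_i\U'_i))\mapsto(g_il_i\U_i\U'_i)$ induces an isomorphism
\[
\Y^\G(\U_\bullet)\times_{\Levi^F}\Y^\Levi(\U'_\bullet)\cong\Y^\G(\U_1\U'_1,\dots,\U_r\U'_r).
\]
Under the K\"unneth isomorphism, $\Sigma\otimes\Sigma$ corresponds to $\Sigma$ and $\delta_j\otimes\delta_j$ corresponds to $\delta_j$.
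\end{lemma}

\begin{proof}
Given a point $(h_i\U_i\U_i')$ on the right, write $h_i^{-1}h_{i+1}\in\U_ic_i\U_{i+1}$ with $c_i\in\U'_i\U'_{i+1}$. By Lang's theorem there are $l_i\in\Levi$ with $l_i^{-1}l_{i+1}=c_i$ and $l_{r+1}=F(l_1)$. They are unique up to a common left factor in $\Levi^F$. As the Lang map is \'etale, setting $g_i=h_il_i^{-1}$ gives the inverse morphism.

The isomorphism commutes with shifts. It maps the product of the closed subvarieties defining $\delta_j$ into the corresponding subvariety on the right. Both are affine space bundles of the same rank over the same base, so they coincide.
\end{proof}

\subsection{Deleting two terms}

Put $\omega(\V_0,\V_1,\V_2,\V_3)=(-1)^n$, where $n$ is the number of roots that occur in $\V_0$ and $\V_2$ but in neither $\V_1$ nor $\V_3$. For a pair $\{\pm\alpha\}$ let $x_i\in\mathbb F_2$ record whether it separates $\V_{i-1}$ from $\V_i$. The pair contributes $(-1)^{x_1x_2x_3}$ to $\omega$. So $\omega$ is a $3$-cocycle: its product over the five faces of any quintuple is $1$. A $3$-cocycle arises similarly for convolution in monodromic Hecke categories \cite{LY}.

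\begin{proposition}\label{assoc}
For $2\le j<r$ we have $\delta_j\delta_j=\omega(\U_{j-1},\U_j,\U_{j+1},\U_{j+2})\,\delta_j\delta_{j+1}$ on $M(\U_\bullet)$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to tori.} We may extend scalars to $K$. Every simple $K\Levi^Fe$-module occurs in some $H_c^*(\Y^\Levi_{\U'},K)e_\theta$. Here $\T$ is an $F$-stable maximal torus of $\Levi$, $\T\U'$ is a Borel subgroup of $\Levi$, and $\theta$ is a character of $\T^F$. Choose $n$ such that $F^n$ acts on $\T$ by $t\mapsto t^Q$ for a power $Q$ of $p$. Regularity of $e$ means that
\begin{equation}\label{reg}
x\mapsto\theta\Big(\prod_{i=0}^{n-1}F^i(\alpha^\vee(x))\Big)\text{ is non-trivial on }\mathbb F_Q^\times
\end{equation}
for every root $\alpha$ of $\G$ that is not a root of $\Levi$.

Let $\mathcal B$ be the set of unipotent radicals of Borel subgroups of $\G$ containing $\T\U'$. Call a quadruple in $\mathcal B$ \emph{good} if the formula holds on $H^*_c(\Y(\V_\bullet),K)e_\theta$ for every sequence $\V_\bullet$ attached to $\T$ that has this quadruple in positions $j-1,\dots,j+2$. Appending $F\U_1$ to $\U_\bullet$ does not change the variety. We apply Lemma \ref{trans} to this longer sequence and the constant sequence $\U'$. It then suffices to show that all quadruples in $\mathcal B$ are good.

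\smallskip
\emph{Step 2: rank one.} Let $\U,\V\in\mathcal B$ differ in a single root, with $\alpha$ in $\U$ and $-\alpha$ in $\V$. We show that $(\U,\V,\U,\V)$ is good, that is, $\delta_j\delta_j+\delta_j\delta_{j+1}=0$.

Let $\varphi:\mathrm{SL}_2\to\G$ be the root homomorphism, and let $u_\pm$ parametrize the upper and lower unitriangular subgroups $\U_\pm$ of $\mathrm{SL}_2$. Given $g=g_{j-1}$, the next three cosets are
\[
g\varphi(u_+(x_1))\V,\qquad g\varphi(u_+(x_1)u_-(x_2))\U,\qquad g\varphi(u_+(x_1)u_-(x_2)u_+(x_3))\V
\]
for a unique $(x_1,x_2,x_3)\in\mathbb A^3$. Identify $\mathrm{SL}_2/\U_-$ with $\mathbb A^2\setminus0$ through the second column. The product map becomes
\[
f:\mathbb A^3\to\mathbb A^2\setminus0,\qquad(x_1,x_2,x_3)\mapsto\big(x_3+x_1(1+x_2x_3),\,1+x_2x_3\big).
\]
All its fibres are curves, so $f$ is flat. It is equivariant for $\U$, acting through $\U/(\U\cap\V)\cong\U_+$.

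Define $\bar\Y$ in the same way as $\Y=\Y(\V_\bullet)$, but replace the coordinates $j$ and $j+1$ by a point $[g_{j-1},m\U_-]$ of $\G\times^\U(\mathrm{SL}_2/\U_-)$ with $g_{j+2}\V=g_{j-1}\varphi(m)\V$. The map $\Y\to\bar\Y$ is a base change of $\G\times^\U f$. So it is flat of relative dimension one, and it has a trace map compatible with base change \cite[Exp.~XVIII, 2.9]{SGA}.

The variety $\Y'$ with both terms deleted is the closed subvariety of $\bar\Y$ on which the second entry of the column is $1$. Over $\Y'$ the fibres are the reduced curves $x_2x_3=0$. The component $x_2=0$ defines $\delta_j\delta_j$, and the component $x_3=0$ defines $\delta_j\delta_{j+1}$. Therefore $\delta_j\delta_j+\delta_j\delta_{j+1}$ equals the composite
\[
H_c^*(\Y)\xrightarrow{\ \text{trace}\ }H_c^{*-2}(\bar\Y)\xrightarrow{\ \text{restriction}\ }H_c^{*-2}(\Y').
\]

It remains to see that $H_c^*(\bar\Y,K)e_\theta=0$. For this we use the homotopy argument of \cite[Section 6]{DL}. The group
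\[
\mathbf S=\{(h,t)\in\T\times\mathbb G_m\mid h^{-1}F(h)=\alpha^\vee(t)\}
\]
acts on $\bar\Y$ by
\[
g_i\mapsto g_ih\ \ (i\le j-1),\qquad g_i\mapsto g_iF(h)\ \ (i\ge j+2),\qquad m\mapsto(h^{-1}mh)\,\mathrm{diag}(t,t^{-1}).
\]
This extends the action of $\T^F$. The identity component $\mathbf S^\circ$ acts trivially on cohomology. It contains the image of the map $\mathbb G_m\to\mathbf S$ sending $x$ to $(\prod_{i=0}^{n-1}F^i(\alpha^\vee(x)),x^{Q-1})$. By \eqref{reg}, $\theta$ is non-trivial on $\T^F\cap\mathbf S^\circ$, and the vanishing follows.

\smallskip
\emph{Step 3: the general case.} Call $(\V_0,\V_1,\V_2,\V_3)$ \emph{trivial} if $\V_1$ lies between $\V_0$ and $\V_2$, or $\V_2$ lies between $\V_1$ and $\V_3$. Then $\omega=1$. Each of the two composites is restriction to a closed subvariety followed by the trace of an iterated affine space bundle. Both subvarieties contain the locus where all four cosets have a common representative, and one of them equals it. They have the same rank over the same base, so they coincide. Thus trivial quadruples are good.

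Now insert between two adjacent terms of a quadruple a radical that lies between them. It belongs to $\mathcal B$. The six orders of deleting the three inner terms of the resulting quintuple form a hexagon. Five of its edges correspond to the five faces of the quintuple. The sixth interchanges the deletions of two non-adjacent terms, and these commute. Deleting the inserted term first is an isomorphism, and $\omega$ is a cocycle. So the original quadruple is good if the other four faces are good.

We use induction on the number of roots of $\V_1$ that are not in $\V_2$. If it is at least two, insert $\V'$ strictly between $\V_1$ and $\V_2$. Two of the other faces are trivial, and the remaining two are good by induction. If it is at most one and the quadruple is not trivial, then $\V_2$ lies between $\V_0$ and $\V_1$, and $\V_1$ lies between $\V_2$ and $\V_3$. After inserting $\V_2$ between $\V_0$ and $\V_1$, all other faces are trivial except possibly $(\V_2,\V_1,\V_2,\V_3)$. In this face insert $\V_1$ between the last two terms. Only $(\V_2,\V_1,\V_2,\V_1)$ remains, and it is good by Step 2.
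\end{proof}

\subsection{The composition law}

We put $\Psi_{\V,\U}=q(\U,\V)^{1/2}\,\Theta_{\V,\U}$ and
\begin{equation}\label{eps}
\epsilon(\U,\V,\W)=\omega(\U,\V,\W,F\U)\,\omega(\V,\W,F\U,F\V)\,\omega(\W,F\U,F\V,F\W).
\end{equation}

\begin{theorem}\label{law}
For $\U,\V,\W\in\cU$ we have $\Psi_{\W,\V}\Psi_{\V,\U}=\epsilon(\U,\V,\W)\Psi_{\W,\U}$.
\end{theorem}

\begin{proof}
Let $\omega_1,\omega_2,\omega_3$ be the three factors in \eqref{eps}, and let $c=q(\U,\V,\W)$. On $M(\U,\V,\W)$, the relations \eqref{shift} give $\Sigma^2\delta_2=c\,\delta_2\Sigma^3=c\,\Sigma\delta_3\Sigma^2$. Hence $\Sigma\delta_2=c\,\delta_3\Sigma^2$. Together with Proposition \ref{assoc} this yields
\begin{align*}
\Theta_{\V,\U}\,\delta_2\delta_3&=\delta_2\Sigma\delta_3=\delta_2\delta_2\Sigma=\omega_2\,\delta_2\delta_3\Sigma,\\
\Theta_{\W,\V}\,\delta_2\delta_3\Sigma&=\delta_2\Sigma\delta_3\Sigma=\delta_2\delta_2\Sigma^2=\omega_3\,\delta_2\delta_3\Sigma^2=\omega_3c^{-1}\,\delta_2\Sigma\delta_2,\\
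\delta_2\Sigma\delta_2&=\Theta_{\W,\U}\,\delta_2\delta_2=\omega_1\,\Theta_{\W,\U}\,\delta_2\delta_3 .
\end{align*}
As $\delta_2\delta_3$ is bijective, $\Theta_{\W,\V}\Theta_{\V,\U}=\epsilon(\U,\V,\W)c^{-1}\Theta_{\W,\U}$. Now apply \eqref{qq}.
\end{proof}

\section{Extending the Morita equivalence}

We trivialize the sign $\epsilon$ and deduce the Morita equivalences. We write $\Aut(\G,F)$ for the group of automorphisms of the algebraic group $\G$ that commute with $F$.

\subsection{The sign cocycle}\label{rays}

Let $\cR$ be the set of rays spanned by the non-zero weights of $\mathrm Z^\circ(\Levi)$ on the Lie algebra $\fg$ of $\G$. For $a\in\cR$ let $\fg_a$ be the sum of the weight spaces on $a$, and let $\U_a$ be the corresponding unipotent subgroup. The rule $F(\U_a)=\U_{Fa}$ defines a permutation $F$ of $\cR$. Let $A$ be the abelian group of permutations generated by $F$ and $-1$. The stabilizer of $\Levi$ in $\Aut(\G,F)$ acts on $\cR$ and centralizes $A$.

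For an $A$-orbit $\Omega$, the image $A_\Omega$ of $A$ in $\mathrm{Sym}(\Omega)$ is regular and abelian. So it is its own centralizer.

A \emph{half} is a subset $P$ with $\cR=P\sqcup-P$. Each $\U\in\cU$ defines the half $\cR(\U)=\{a\mid\U_a\subseteq\U\}$. For an $A$-invariant function $m:\cR\to\mathbb Z$ put
\[
\omega_m(P_0,P_1,P_2,P_3)=\prod_{a\in(P_0\cap P_2)\setminus(P_1\cup P_3)}(-1)^{m(a)},
\]
and define $\epsilon_m$ from $\omega_m$ by \eqref{eps}. For $m(a)=\dim\fg_a$ we recover $\omega$ and $\epsilon$.

\begin{lemma}\label{split}
Let $\mathcal W$ be the group of permutations of $\cR$ that centralize $A$ and preserve $m$. For every half $P$ there is a function $\kappa:\mathcal W\to\cO^\times$ with $\kappa(1)=1$ and
\[
\kappa(ww')=\kappa(w)\kappa(w')\,\epsilon_m(ww'P,wP,P)\qquad\text{for all }w,w'\in\mathcal W.
\]
\end{lemma}

\begin{proof}
We first check that $\epsilon_m$ is a $2$-cocycle on the set of halves. Given $P_0,\dots,P_3$, put $P_{i+4}=FP_i$. Multiply the cocycle identities of $\omega_m$ for the quintuples $(P_i,\dots,P_{i+4})$ with $0\le i\le3$. The eight faces that omit an end term cancel, since $\omega_m$ is $F$-invariant. The other twelve faces are the factors of the four values of $\epsilon_m$ on the faces of $(P_0,\dots,P_3)$.

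Moreover $\epsilon_m$ is $\mathcal W$-invariant, and it equals $1$ when two adjacent arguments agree. So $c_P(w,w')=\epsilon_m(ww'P,wP,P)$ is a normalized $2$-cocycle of $\mathcal W$ whose class does not depend on $P$. We may therefore choose $P$ freely.

Suppose first that $\cR=\Omega$ is a single orbit, so that $\mathcal W=A_\Omega$. If $-1\in\langle F\rangle$, then $A_\Omega$ is cyclic. Otherwise we choose $P$ to be $F$-stable, and then $c_P$ is inflated from $A_\Omega/\langle F\rangle$, which has order two. In both cases $c_P$ is the coboundary of a function $\kappa_\Omega$ whose values are roots of unity of order dividing $2|A|$.

In general $\mathcal W$ is a product of wreath products $A_\Omega\wr S_n$, one for each isomorphism type of orbits with a given value of $m$. Identify the orbits of each type, and choose the same half on all of them. The function $\epsilon_m$ is the product of its analogues for the orbits. Hence we may define $\kappa$ on an element of $A_\Omega\wr S_n$ with components $a_1,\dots,a_n\in A_\Omega$ to be $\prod_i\kappa_\Omega(a_i)$.
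\end{proof}

\subsection{The extension}

Let $\Gamma$ be the stabilizer of $(\Levi,e)$ in $\Aut(\G,F)$. Each $\gamma\in\Gamma$ gives isomorphisms $\gamma_*:M_\U\to M_{\gamma\U}$ by transport of structure, and $\gamma_*\Psi_{\V,\U}=\Psi_{\gamma\V,\gamma\U}\gamma_*$.

\begin{theorem}\label{extend}
Let $e$ be regular. Take $\kappa$ as in Lemma \ref{split} for $m(a)=\dim\fg_a$ and $P=\cR(\U)$. Then
\[
T(\gamma)=\kappa(\gamma)\,\Psi_{\U,\gamma\U}\,\gamma_*
\]
defines an action of $\Gamma$ on $M_\U$ with $T(\gamma)(gxl)=\gamma(g)\,T(\gamma)(x)\,\gamma(l)$ for $g\in\G^F$, $x\in M_\U$, $l\in\Levi^F$. If $\gamma$ acts trivially on $\cR$, then $T(\gamma)=\gamma_*$.
\end{theorem}

\begin{proof}
By Theorem \ref{law},
\[
T(\gamma)T(\gamma')=\kappa(\gamma)\kappa(\gamma')\,\epsilon(\gamma\gamma'\U,\gamma\U,\U)\,\Psi_{\U,\gamma\gamma'\U}\,(\gamma\gamma')_*=T(\gamma\gamma').
\]
The other assertions hold because the $\Psi_{\V,\U}$ are bimodule maps, $\Psi_{\U,\U}=1$ and $\kappa(1)=1$.
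\end{proof}

\subsection{Morita equivalences for overgroups}

From now on $e=e_s^{\Levi^F}$ and \eqref{star} holds.

\begin{definition}\label{algext}
An \emph{algebraic extension} of $\G^F$ is a finite group $E$ with normal subgroup $\G^F$, together with a homomorphism $E\to\Aut(\G,F)$ that induces the conjugation action on $\G^F$ and sends each $g\in\G^F$ to $\ad(g)$.
\end{definition}

An example is $\hat\G^F$ for a reductive group $\hat\G$ with identity component $\G$. Given $E$, we put $N=\N_E(\Levi,e)$, so that $N\cap\G^F=N_0$. We also put
\[
\cD=(\G^F\times(\Levi^F)^{\opp})\Delta N=(\G^F\times1)\Delta N\cong\G^F\rtimes N,
\]
and write $\tilde X=\Ind_\cD^{E\times N^{\opp}}X$. Note that $\cD$ contains $\G^F\times N_0^{\opp}$. Elements of $\Levi^F$ act trivially on $\cR$. So Theorem \ref{extend} makes $M_\U$ an $\cO\cD$-module extending the bimodule structure. We call this module, and its twists by linear characters of $N/\Levi^F$, the \emph{standard extensions} of $M_\U$.

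\begin{lemma}\label{frattini}
In the minimal case, if $E$ fixes $e_s^{\G^F}$ then $E=\G^FN$.
\end{lemma}

\begin{proof}
Let $(\T,\theta)$ be a pair in the rational series of $s$ in $\Levi$. By minimality, the coroots of $\Levi$ are the coroots in the $\mathbb Q$-span of those for which the character in \eqref{reg} is trivial. So $(\T,\theta)$ determines $\Levi$, and hence $e$. Every maximal torus of $\G^*$ containing $s$ lies in $\Levi^*$. Thus every pair in the series of $s$ in $\G$ is $\G^F$-conjugate to a pair in the series of $s$ in $\Levi$. Applying this to ${}^x(\T,\theta)$ for $x\in E$ gives $x\in\G^FN$.
\end{proof}

\begin{theorem}\label{morita}
Let $E$ be an algebraic extension with $E=\G^FN$, and let $M$ be a standard extension of $M_\U$. Then $\tilde M$ induces a Morita equivalence between $\cO Ne$ and $\cO Ee_s^{\G^F}$.
\end{theorem}

\begin{proof}
Twisting by a character of $N/\Levi^F$ is harmless, so we take $M$ untwisted. We use Marcus's theorem and its converse \cite[Theorem 1.7 and Lemma 1.10]{Ru2}: for a module $M$ over such a diagonal group that is projective on both sides, $\tilde M$ is a Morita bimodule if and only if $M$ is a Morita bimodule between $\cO N_0e$ and $\cO\G^Fe_s^{\G^F}$. The action of $N_0$ given by Theorem \ref{extend} does not depend on $E$. So it suffices to treat one algebraic extension.

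As in \cite[Section 7]{BDR}, take a regular embedding $\G\subseteq\tilde\G$ and let $E=\tilde\G^F$. Then $N=N_0\tilde\Levi^F$, where $\tilde\Levi=\Levi\mathrm Z(\tilde\G)$. Since $\tilde\Levi^F$ acts trivially on $\cR$, the restriction of $\tilde M$ to $\tilde\G^F\times(\tilde\Levi^F)^{\opp}$ is $H_c^{\dim}(\Y_\U^{\tilde\G},\cO)e$.

Let $J$ be a set of representatives for the $(\tilde\Levi^*)^{F^*}$-classes of semisimple $\ell'$-elements above $s$, and write $e_t=e_t^{\tilde\Levi^F}$. Then $e=\sum_{t\in J}e_t$, and $e_s^{\G^F}$ is the sum of the distinct idempotents $e_t^{\tilde\G^F}$. Each $\C_{\tilde\G^*}(t)$ is connected, hence contained in $\tilde\Levi^*$. By \cite[Theorem 11.8]{BR}, $\tilde Me_t$ is a Morita bimodule between $\cO\tilde\Levi^Fe_t$ and $\cO\tilde\G^Fe_t^{\tilde\G^F}$.

We use the duality of relative Weyl groups. Since $\C_{\tilde\G^*}(t)\subseteq\tilde\Levi^*$, the group $N/\tilde\Levi^F$ permutes the $e_t$ freely. A rational element conjugating $t\in J$ to $t'\in J$ maps to $\C_{\G^*}(s)^{F^*}$, so it normalizes $\tilde\Levi^*$ by \eqref{star}. Hence the orbits of $N$ are the fibres of $e_t\mapsto e_t^{\tilde\G^F}$. It follows that
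\[
\tilde M\cong\bigoplus_{t\in J/N}\tilde Me_t\otimes_{\cO\tilde\Levi^F}e_t\cO N .
\]
Each $e_t\cO N$ is a Morita bimodule between $\cO\tilde\Levi^Fe_t$ and the factor of $\cO N$ cut out by the orbit sum of $e_t$. So $\tilde M$ is a Morita bimodule.
\end{proof}

\section{Splendid Rickard equivalences}

We construct a resolution of a standard extension, starting from a Sylow $\ell$-subgroup of $N$. Throughout, $E$ is an algebraic extension with $E=\G^FN$.

\subsection{Stable parabolic subgroups}

\begin{proposition}\label{parabolic}
In the minimal case, every $\ell$-subgroup $S$ of $N$ normalizes some $\U\in\cU$.
\end{proposition}

\begin{proof}
Take $(\T,\theta)$ in the series of $s$ in $\Levi$, and let $X=X(\T)$. By \cite[Section 5]{DL}, $\theta$ corresponds to an element of $X\otimes\mathbb Q/\mathbb Z$. It has $\ell'$-order, so it lifts to some $\lambda\in X\otimes\mathbb Z_{(\ell)}$. Let $\Phi_\lambda$ be the set of coroots that take integral values on $\lambda$, and let $V\subseteq X\otimes\mathbb R$ be its annihilator. By minimality $V=X(\Levi)\otimes\mathbb R$. The members of $\cU$ correspond to the chambers cut out in $V$ by the coroots. We must find an $S$-fixed vector in one of these chambers.

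For $x\in S$ the pair ${}^x(\T,\theta)$ is geometrically conjugate to $(\T,\theta)$ in $\Levi$. So some $\ad(l)x$ with $l\in\Levi$ normalizes $\T$ and fixes $\lambda+X$. The automorphisms of $X$ obtained in this way form a finite group. Let $R$ be a Sylow $\ell$-subgroup of it. Then $R$ and $S$ have the same image in $\mathrm{GL}(V)$. Replacing $\lambda$ by $\sum_{x\in R}x\lambda\equiv|R|\lambda$ does not change $\Phi_\lambda$. So we may assume that $R$ fixes $\lambda$.

Let $\Phi'\supseteq\Phi_\lambda$ be the root system of coroots vanishing on $V^R$. It suffices to show that $\Phi'$ vanishes on $V$. Consider the affine arrangement of $\Phi'$ in the dual space of $\mathbb R\Phi'$. The facet containing the image of $\lambda$ is $R$-stable. Its direction is the image of $V$, on which $R$ has no non-zero fixed vector.

This facet is a product of simplices, one for each irreducible component of $\Phi'$. The stabilizer in $R$ of a component fixes exactly one point of the corresponding simplex. Hence it permutes the $n$ vertices transitively, $n$ is a power of $\ell$, and $\lambda$ maps to the barycentre. Barycentric coordinates are integer multiples of affine roots, so $1/n\in\mathbb Z_{(\ell)}$. Thus $n=1$. The facet is a point, and $\Phi'$ vanishes on $V$.
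\end{proof}

\subsection{Dimensions of fixed point varieties}

Let $Q$ be an $\ell$-subgroup of $N$ fixing $a\in\cR$. Then
\begin{equation}\label{mult}
\dim\fg_a^Q=\dim\fg_{Fa}^Q=\dim\fg_{-a}^Q .
\end{equation}
Indeed, $\dim\fg_a^Q=\dim\C_{\U_a}(Q)$, and $F$ maps $\C_{\U_a}(Q)$ bijectively onto $\C_{\U_{Fa}}(Q)$. By \cite[Proposition 3.4]{BDR}, the groups $\C_{\U_{\pm a}}(Q)$ are the unipotent radicals of two parabolic subgroups of the centralizer of $Q$ in $\langle\Levi,\U_a,\U_{-a}\rangle$, and these have a common Levi complement. This gives the second equality.

If $Q$ normalizes $\U$, we put
\[
d_\U(Q)=\dim\Y^{\C_\G(Q)}_{\C_\U(Q)}=\dim\Big(\bigoplus_{a\in\cR(\U)\setminus F\cR(\U)}\fg_a\Big)^Q .
\]
This function need not be constant on $N$-conjugacy classes. The next lemma corrects it. Huang \cite{Hu} proves an existence theorem for fusion-stable endosplit resolutions; we need an explicit form for the whole group $N$.

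\begin{lemma}\label{dimension}
In the minimal case, let $S$ be a Sylow $\ell$-subgroup of $N$ that normalizes $\U$. There are a conjugation invariant function $d$ on the $\ell$-subgroups of $N$, finitely many $\overline{\mathbb F}_pS$-modules $\mathbb V_i$, and integers $k_i$, such that
\[
d(Q)=d_\U(Q)+2\sum_ik_i\dim\mathbb V_i^Q\qquad\text{for all }Q\le S.
\]
\end{lemma}

\begin{proof}
Let $\Omega$ be an $A$-orbit in $\cR$. Its stabilizer in $N$ acts on it through a subgroup of $A_\Omega$. Let $B_\Omega$ be the Sylow $\ell$-subgroup of this subgroup. By Proposition \ref{parabolic} it stabilizes a half of $\Omega$, so $-1\notin B_\Omega$. Call $\Omega$ \emph{odd} if $-1\in\langle F\rangle B_\Omega$.

For an $\ell$-subgroup $Q$ of $N$, let $\bar Q_\Omega\le B_\Omega$ be the image of the stabilizer of $\Omega$ in $Q$. For $a\in\Omega$ put $m_Q(\Omega)=\dim\fg_a^{Q_a}$, where $Q_a$ is the stabilizer of $a$. By \eqref{mult} this does not depend on $a$. Define
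\[
d(Q)=\sum_{\Omega}[B_\Omega:\bar Q_\Omega]\,m_Q(\Omega),
\]
where $\Omega$ runs over the odd orbits modulo $Q$. This function is conjugation invariant.

For each $\Omega$ choose $a\in\Omega$ and put $\mathbb V_\Omega=\bigoplus_{b\in Sa}\fg_b$. For $Q\le S$ we have
\[
f_\Omega(Q):=\dim\mathbb V_\Omega^Q=\sum_{\Omega'}[\bar S_{\Omega'}:\bar Q_{\Omega'}]\,m_Q(\Omega'),
\]
where $\Omega'$ runs over the $S$-translates of $\Omega$ modulo $Q$. So $f_\Omega$ does not depend on $a$. Let $n_\Omega$ be the number of $\bar S_\Omega$-orbits in $\Omega\cap(\cR(\U)\setminus F\cR(\U))$. On subgroups of $S$, summing over $\Omega$ modulo $S$, we obtain
\[
d_\U=\sum_\Omega n_\Omega f_\Omega,\qquad d=\sum_{\Omega\text{ odd}}[B_\Omega:\bar S_\Omega]f_\Omega .
\]
It remains to show that corresponding coefficients have the same parity.

The half $\cR(\U)$ attaches signs to the points of $\Omega/\bar S_\Omega$, and $n_\Omega$ counts the changes from $-$ to $+$ along the cycles of $F$. If $-1\in\langle F\rangle\bar S_\Omega$, there is a single cycle, and going halfway round it reverses the sign. Then $n_\Omega$ is odd. Otherwise there are two cycles, interchanged by $-1$, and they contribute equally. Then $n_\Omega$ is even. This settles the orbits that are not odd.

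Let $\Omega$ be odd. If $-1\in\langle F\rangle$, then $n_\Omega$ is odd. The group $A_\Omega$ is cyclic and $B_\Omega$ misses its involution, so $|B_\Omega|$ is odd too. If $-1\notin\langle F\rangle$, then $\langle F\rangle$ has index two in $A_\Omega$ and does not contain $B_\Omega$. So $\ell=2$. The group $B_\Omega$ embeds in $A_\Omega/\{\pm1\}$, hence is cyclic, and all its proper subgroups lie in $\langle F\rangle$. Therefore $n_\Omega$ is odd if and only if $\bar S_\Omega=B_\Omega$, that is, if and only if $[B_\Omega:\bar S_\Omega]$ is odd.
\end{proof}

\subsection{Construction of the complex}

For a finite group acting on a variety $\mathbf X$, Rickard \cite{Ri1} represents $R\Gamma_c(\mathbf X,\cO)$ by a bounded complex $G\Gamma_c(\mathbf X,\cO)$ of $\ell$-permutation modules. The vertices of its terms fix points of $\mathbf X$, and $\Br_RG\Gamma_c(\mathbf X,\cO)\cong G\Gamma_c(\mathbf X^R,k)$.

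\begin{theorem}\label{main}
Assume \eqref{star}, and let $E$ be an algebraic extension of $\G^F$ with $E=\G^FN$. There is a bounded complex $C$ of $\cO\cD$-modules whose only non-zero cohomology module is a standard extension $M$ of $M_\U$, such that $\tilde C$ induces a splendid Rickard equivalence between $\cO Ne$ and $\cO Ee_s^{\G^F}$. The bimodule $\tilde M$ induces a Morita equivalence between these algebras.
\end{theorem}

\begin{proof}
The last assertion is Theorem \ref{morita}. In Steps 1 to 3 we assume the minimal case. Let $S$ be a Sylow $\ell$-subgroup of $N$. By Theorem \ref{law}, the maps $\Psi_{\V,\U}$ identify the standard extensions for different radicals. So by Proposition \ref{parabolic} we may assume that $S$ normalizes $\U$.

\smallskip
\emph{Step 1: the choice of $M$.} For $x\in S$ we have $T(x)=\kappa(x)x_*$, and $\kappa|_S$ is a linear character trivial on $S\cap\Levi^F$. Suppose that $x$ and ${}^nx$ lie in $S$, where $n\in N$. Then ${}^nx$ normalizes both $\U$ and ${}^n\U$, so it commutes with $\Psi_{\U,{}^n\U}$. Hence $T(n)T(x)T(n)^{-1}=\kappa(x)({}^nx)_*$, which gives $\kappa({}^nx)=\kappa(x)$. By the focal subgroup theorem, $\kappa|_S$ extends to a linear character of $N/\Levi^F$. Twisting by its inverse gives a standard extension $M$ on which every $x\in S$ acts as $x_*$.

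\smallskip
\emph{Step 2: the Sylow subgroup.} The group $\cD_S=(\G^F\times1)\Delta S$ acts on $\Y_\U$. We apply the results of \cite{BDR} on disconnected groups to $\G\rtimes S$ and its Levi subgroup $\Levi\rtimes S$.

By the proof of \cite[Lemma 3.7]{BDR}, an $\ell$-subgroup of $\cD_S$ with a fixed point on $\Y_\U$ is $\G^F$-conjugate to $\Delta Q$ for some $Q\le S$. By \cite[Proposition 3.4]{BDR}, the fixed point variety of $\Delta Q$ is $\Y^{\C_\G(Q)}_{\C_\U(Q)}$. This is a disjoint union of copies of the variety for $\C^\circ_\G(Q)$. By \cite[Proposition 4.11 and Theorem 4.14]{BDR}, $\br_Q(e)$ is a regular idempotent for the Levi subgroup $\C^\circ_\Levi(Q)$ of $\C^\circ_\G(Q)$. So \eqref{vanish} shows that $\Br_{\Delta Q}(G\Gamma_c(\Y_\U,\cO)e)$ has cohomology only in degree $d_\U(Q)$.

Regard the modules $\mathbb V_i$ of Lemma \ref{dimension} as affine spaces on which $\cD_S$ acts through $S$. The cohomology of $G\Gamma_c(\mathbb V_i,\cO)$ is the trivial module $\cO$. Its Brauer quotient at $Q$ has cohomology only in degree $2\dim\mathbb V_i^Q$. Put
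\[
C_S=G\Gamma_c(\Y_\U,\cO)e\otimes_\cO\bigotimes_iG\Gamma_c(\mathbb V_i,\cO)^{\otimes k_i},
\]
where negative powers are powers of the dual. Then $H^*(C_S)=M|_{\cD_S}$, and the terms of $C_S$ are relatively $\Delta S$-projective. If $R\le\cD_S$ is an $\ell$-subgroup with image $Q$ in $S$, then $\Br_R(C_S)$ has cohomology only in degree $d(Q)$.

\smallskip
\emph{Step 3: induction.} Put $C'=\Ind_{\cD_S}^\cD C_S$, and let $R$ be an $\ell$-subgroup of $\cD$. As a complex of vector spaces, $\Br_R(C')$ is a direct sum of complexes $\Br_{R'}(C_S)$ for conjugates $R'\le\cD_S$ of $R$. The images of these $R'$ in $N$ are conjugate, and $d$ is conjugation invariant. By (E1), $C'$ is endosplit. The same argument shows that $\tilde C'$ is endosplit for $E\times N^{\opp}$.

The index $[\cD:\cD_S]=[N:S]$ is prime to $\ell$, so $M$ is a direct summand of $H^*(C')$. By (E2), $C'$ has a direct summand $C$ with $H^*(C)=M$, and we take $C$ without contractible summands. Then $\tilde C$ is splendid and endosplit, with cohomology $\tilde M$. By Theorem \ref{morita} and Proposition \ref{rickard}, it induces a Rickard equivalence.

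\smallskip
\emph{Step 4: the general case.} Let $\Levi_0\subseteq\Levi$ be dual to the smallest Levi subgroup containing $\C^\circ_{\G^*}(s)$. Put $e_0=e_s^{\Levi_0^F}$ and $N_1=\N_E(\Levi_0,e_0)$. The group $N$ is an algebraic extension of $\Levi^F$, so Lemma \ref{frattini} gives $N=\Levi^F(N\cap N_1)$. Hence $N_1=(N_1\cap\G^F)(N\cap N_1)$.

By \cite[(7.1)]{BDR}, the group $(N_1\cap\G^F)/\Levi_0^F$ corresponds under duality to $\C_{\G^*}(s)^{F^*}\Levi_0^*/\Levi_0^*$. It is an $\ell'$-group, because the exponent of $\C_{\G^*}(s)/\C^\circ_{\G^*}(s)$ divides the order of $s$. It normalizes $(\Levi,e)$ by \eqref{star}. Thus $N_1\le N$ and $N=\Levi^FN_1$.

The minimal case, applied to $(\G,E,\Levi_0)$ and to $(\Levi,N,\Levi_0)$, gives complexes $C_1$ and $C_2$ with cohomology modules $M_1$ and $M_2$. Let $M$ be a standard extension of $M_\U$. On each of $M$, $M_1$, $M_2$, an element $n\in N_1$ acts as a scalar multiple of $\Theta\circ n_*$. By Lemma \ref{trans}, $\Theta\otimes\Theta$ corresponds to $\Theta$. Therefore
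\[
M\otimes_{\cO\Levi^F}M_2\cong M_1\otimes\lambda
\]
as $\G^F\rtimes N_1$-modules, for some linear character $\lambda$ of $N_1/\Levi_0^F$.

We twist $C_1$ by the $\ell'$-part of $\lambda$, which keeps it splendid. The $\ell$-part of $\lambda$ is trivial on $N_1\cap\Levi^F$. So it is a character of $N/\Levi^F$, and we absorb it into $M$. Now $\lambda=1$, and hence $\tilde M\cong\tilde M_1\otimes_{\cO N_1}\tilde M_2^\vee$ as bimodules graded by $E/\G^F$. The complex $\tilde C_1\otimes_{\cO N_1}\tilde C_2^\vee$ induces a splendid Rickard equivalence and has cohomology $\tilde M$. It is graded by $E/\G^F$, so it is induced from its identity component $C$, which is a complex of $\cO\cD$-modules.
\end{proof}

The correction in Step 2 cannot be omitted for an arbitrary $\U$.

\begin{example}\label{counter}
Let $\G^F=\mathrm{SL}_4(5)$ and $\ell=3$. Let $\Levi=\T$ be a maximal torus on which $F(t_1,t_2,t_3,t_4)=(t_2^5,t_1^5,t_4^5,t_3^5)$. Let $\chi$ be a character of $\mathbb F_{25}^\times$ of order $8$, and put $\theta(x,x^5,y,y^5)=\chi(xy^3)$. Then \eqref{reg} holds for all roots. The character $\theta$ is fixed by an element $n\in\N_{\G^F}(\T)$ acting by $t\mapsto(t_4,t_3,t_1,t_2)$.

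For $\zeta$ of order $3$, the element $n$ conjugates $Q_1=\langle(\zeta,\zeta^{-1},\zeta,\zeta^{-1})\rangle$ to $Q_2=\langle(\zeta^{-1},\zeta,\zeta,\zeta^{-1})\rangle$. If $\U$ corresponds to the ordering $1,3,2,4$ of the coordinates, then $d_\U(Q_1)=0$ and $d_\U(Q_2)=2$. So the Brauer quotients of $G\Gamma_c(\Y_\U,\cO)e$ at $\Delta Q_1$ and $\Delta Q_2$ have their non-zero cohomology in different degrees. This complex therefore does not extend to $N_0$, and the extension asserted in \cite[Theorem 1.1]{BDR} fails for this parabolic subgroup. The results of \cite{BDR} used above are not affected.

For the ordering $1,2,3,4$ both degrees are $0$. So the complex depends on $\U$, even up to shift and homotopy. The same computation applies to $\mathrm{GL}_4(5)$, where $N_0=\Levi^F$. Thus the independence discussed in \cite[Remark 5.12]{Ru2} does not hold in general.
\end{example}

\section{Quasi-simple groups and local subgroups}

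We realize all automorphisms of a quasi-simple group of Lie type as algebraic automorphisms of a larger reductive group. We then prove the local statement.

\subsection{Restriction of scalars}\label{scalars}

The method is due to Digne \cite{Di} and was used for field automorphisms in \cite[Section 5]{Ru2}. A twisted form also appears in \cite{Hyp}.

\begin{theorem}\label{simple}
Let $\G$ be simple and simply connected with $\G^F/\mathrm Z(\G^F)$ simple, and assume \eqref{star}. Then the conclusions of Theorem \ref{A} hold for every finite group $E$ with normal subgroup $\G^F$ and $E=\G^FN$.
\end{theorem}

\begin{proof}
Let $\phi$ be the special isogeny in types $B_2$ and $F_4$ for $p=2$, and in type $G_2$ for $p=3$. In all other cases let $\phi$ be the field endomorphism over $\mathbb F_p$. Let $\Gamma_0$ be the group of pinned algebraic automorphisms of $\G$. We may assume that $F=\phi^f\gamma$ with $\gamma\in\Gamma_0$. By Steinberg's theorem \cite[Section 2.5]{GLS},
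\[
\Aut(\G^F)=\G_{\mathrm{ad}}^F\rtimes\big((\langle\phi\rangle\times\C_{\Gamma_0}(\gamma))/\langle F\rangle\big).
\]
Put
\[
\underline\G=\{(g_i)_{i\in\mathbb Z}\mid g_i\in\G,\ g_{i+f}=\gamma(g_i)\}\cong\G^f,\qquad\tau(g)_i=g_{i+1},\qquad\underline F(g)_i=\phi(g_{i+1}).
\]
Then $\underline F$ is a Steinberg endomorphism, and $g\mapsto g_0$ identifies $\underline\G^{\underline F}$ with $\G^F$. It also identifies the fixed point groups of the adjoint quotients.

Let $\G_{\mathrm{ad}}^F$ act on $\underline\G$ by conjugation, let $\phi$ act as $\tau^{-1}$, and let $\C_{\Gamma_0}(\gamma)$ act componentwise. Since $\tau^f$ acts as $\gamma$, this defines a homomorphism $\Aut(\G^F)\to\Aut(\underline\G,\underline F)$ that lifts the action on $\G^F$. So $E$ is an algebraic extension of $\underline\G^{\underline F}$.

For a closed subgroup $\mathbf H$ of $\G$ put
\[
\underline{\mathbf H}=\{g\in\underline\G\mid\phi^i(g_i)\in\mathbf H\text{ for }-f<i\le0\}.
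\]
If $\mathbf H$ is $F$-stable, the defining condition holds for all $i$. It follows that $\underline\Levi$ is an $\underline F$-stable Levi subgroup, with the same stabilizer in $\Aut(\G^F)$ as $\Levi$.

The equations defining $\Y_{\underline\U}$ say that the coset of $g_i$ equals that of $\phi(g_{i+1})$ for $-f<i<0$, and that $g_0^{-1}F(g_0)\in\U F(\U)$. So $g\mapsto g_0$ gives an equivariant isomorphism $\Y_{\underline\U}\cong\Y_\U$, as in \cite[Proposition 5.3]{Ru2}.

The dual of $\underline\G$ is $(\G^*)^f$, with the factors permuted cyclically by the dual of $\underline F$. Projection to one factor identifies the fixed point groups and, as in \cite[Corollary 5.5]{Ru2}, the rational series. Centralizers and Levi subgroups are formed componentwise, so \eqref{star} holds for $\underline\G$. Now apply Theorem \ref{main} to $\underline\G$.
\end{proof}

\subsection{Local subgroups}

\begin{theorem}\label{local}
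In the situation of Theorem \ref{main} or Theorem \ref{simple}, let $Q$ be an $\ell$-subgroup of $\Levi^F$. Then the bimodule $H_c^{\dim}(\Y^{\N_\G(Q)}_{\C_\U(Q)},\cO)\br_Q(e)$ extends to $(\N_{\G^F}(Q)\times\N_{\Levi^F}(Q)^{\opp})\Delta\N_N(Q)$.
\end{theorem}

\begin{proof}
Put $\mathbf H=\C^\circ_\G(Q)$. The variety in the statement is $\N_{\G^F}(Q)\times_{\mathbf H^F}\Y^{\mathbf H}_{\C_\U(Q)}$. In the notation of \ref{scalars} we have $\C^\circ_{\underline\G}(Q)=\underline{\mathbf H}$, and this variety is unchanged on passing to $\underline\G$. So we may assume that $E$ is an algebraic extension.

As in the proof of Theorem \ref{main}, $\br_Q(e)$ is regular for the Levi subgroup $\C^\circ_\Levi(Q)$ of $\mathbf H$. Apply Theorem \ref{law} in $\mathbf H$ to the radicals $\C_\V(Q)$ with $\V\in\cU$. The resulting sign is the function $\epsilon_m$ on halves of $\cR$, for $m(a)=\dim\fg_a^Q$. This $m$ is invariant under $\N_N(Q)$, and it is invariant under $A$ by \eqref{mult}.

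Take $\kappa$ from Lemma \ref{split} for this $m$. As in Theorem \ref{extend}, the operators
\[
\kappa(n)\,\Psi_{\C_\U(Q),\,\C_{{}^n\U}(Q)}\,n_*\qquad(n\in\N_N(Q))
\]
make $H_c^{\dim}(\Y^{\mathbf H}_{\C_\U(Q)},\cO)\br_Q(e)$ a module for $\mathbf H^F\rtimes\N_N(Q)$. The subgroup $\N_{\Levi^F}(Q)$ acts trivially on $\cR$, so its action is the natural one. Inducing to $\N_{\G^F}(Q)\rtimes\N_N(Q)$ gives the required extension.
\end{proof}

Let $C_Q$ be a block of $\N_{\Levi^F}(Q)$ occurring in $\br_Q(e)$. Truncating by $C_Q$ gives an extension to the stabilizer of $C_Q$ in $\N_N(Q)$. This is the only point in the proof of \cite[Theorem 5.11]{Ru2} at which the hypothesis on $\sigma$ is used. So the local Morita equivalences of that theorem also hold without it.

\begin{thebibliography}{EEKLS}

\bibitem[BDR]{BDR} C.~Bonnaf\'e, J.-F.~Dat, R.~Rouquier, \emph{Derived categories and Deligne--Lusztig varieties II}, Ann. of Math. 185 (2017), 609--670.

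\bibitem[BR]{BR} C.~Bonnaf\'e, R.~Rouquier, \emph{Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig}, Publ. Math. IH\'ES 97 (2003), 1--59.

\bibitem[DL]{DL} P.~Deligne, G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976), 103--161.

\bibitem[Di]{Di} F.~Digne, \emph{Descente de Shintani et restriction des scalaires}, J. London Math. Soc. 59 (1999), 867--880.

\bibitem[EEKLS]{EEKLS} C.~Eaton, F.~Eisele, R.~Kessar, M.~Linckelmann, A.~A.~Schaeffer Fry, \emph{On $2$-blocks with quaternion defect groups}, arXiv:2608.12052.

\bibitem[Et]{Et} A.~Eteve, \emph{Jordan decomposition, categorical traces and Deligne--Lusztig theory}, arXiv:2501.04113.

\bibitem[Fa]{Fan} X.~Fan, \emph{Brauer's Problem 21, the H\'ethelyi--K\"ulshammer conjecture at height zero, and Navarro's Problem 2.5}, arXiv:2612.02126.

\bibitem[GLS]{GLS} D.~Gorenstein, R.~Lyons, R.~Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.

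\bibitem[Hu]{Hu} X.~Huang, \emph{Fusion-stable endosplit $p$-permutation resolutions}, arXiv:2609.15971.

\bibitem[Ka]{Ka} T.~Kaletha, \emph{Supercuspidal $L$-packets}, arXiv:1912.03274.

\bibitem[Li]{Li} M.~Linckelmann, \emph{The block theory of finite group algebras, Vol. II}, Cambridge Univ. Press, 2018.

\bibitem[LY]{LY} G.~Lusztig, Z.~Yun, \emph{Corrigendum to `Endoscopy for Hecke categories, character sheaves and representations'}, Forum Math. Pi 9 (2021), e11.

\bibitem[NH]{Hyp} \emph{Normal subgroups and hyperfocal subalgebras at odd primes}, preprint, arXiv:2612.30381.

\bibitem[Ri1]{Ri1} J.~Rickard, \emph{Finite group actions and \'etale cohomology}, Publ. Math. IH\'ES 80 (1994), 81--94.

\bibitem[Ri2]{Ri2} J.~Rickard, \emph{Splendid equivalences: derived categories and permutation modules}, Proc. London Math. Soc. 72 (1996), 331--358.

\bibitem[Ru1]{Ru1} L.~Ruhstorfer, \emph{On the Bonnaf\'e--Dat--Rouquier Morita equivalence}, arXiv:1812.07354.

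\bibitem[Ru2]{Ru2} L.~Ruhstorfer, \emph{Derived equivalences and equivariant Jordan decomposition}, arXiv:2010.04468. Numbering as in the version of October 2020.

\bibitem[SGA4]{SGA} M.~Artin, A.~Grothendieck, J.-L.~Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome 3}, Lecture Notes in Math. 305, Springer, 1973.

\bibitem[So]{So} M.~Solleveld, \emph{Endoscopy for representations of disconnected reductive groups over finite fields}, arXiv:2507.16304.

\end{thebibliography}

\end{document}
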